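\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\Prob}{\mathcal P}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Finite Models for Spaces with Ricci Bounds]{Finite Models for Metric Measure Spaces with Ricci Bounds and Stationary Couplings of Brownian Motions}
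\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We approximate spaces with synthetic lower Ricci bounds by finite reversible Markov chains which themselves obey lower Ricci bounds. For compact length spaces we prove that
\begin{itemize}
\item a space satisfies $\RCD(0,\infty)$ if and only if it is a limit of finite Markov chains with nonnegative entropic Ricci curvature in the sense of Erbar--Maas, and the same chains can be taken to be nonnegatively curved in the sense of Bakry--\'Emery and of Ollivier;
\item every $\RCD(K,N)$ space with $K<0$ is a limit of finite Markov chains with entropic Ricci curvature at least $61NK$.
\end{itemize}
If the dimension is finite, the discrete transport spaces converge to the Wasserstein space in the Gromov--Hausdorff sense. The proofs come from a coupling which characterizes nonnegative Ricci curvature: for each $\tau>0$ two Brownian motions can be coupled so that the pair is a reversible Markov process with invariant law $p_\tau(x,y)\,m(dx)\,m(dy)$.
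\end{abstract}

\section{Ricci Bounds for Metric Measure Spaces and for Markov Chains}

In what follows, $(X,d)$ is a compact length space with more than one point and $m$ is a Borel probability measure on it with full support. The space $\Prob(X)$ of probability measures carries the Wasserstein distance $W_2$ and the entropy $\Ent(\rho\,m)=\int\rho\log\rho\,dm\ge0$. We often identify $\rho$ with $\rho\,m$.

The condition $\RCD(K,\infty)$ requires that $\Ent$ is $K$-convex and that the Cheeger energy is quadratic. By \cite[Thm.~5.1]{AGS2} it holds if and only if each $\mu_0\in\Prob(X)$ is the starting point of a continuous curve with
\begin{equation}\label{evi}
e^{K(t-s)}W_2^2(\mu_t,\sigma)-W_2^2(\mu_s,\sigma)\le 2\int_0^{t-s}e^{Ku}du\cdot\big(\Ent(\sigma)-\Ent(\mu_t)\big)
\end{equation}
for all $0\le s<t$ and all $\sigma$ of finite entropy. For the finite-dimensional condition $\RCD(K,N)$, $N\ge1$, see \cite{EKS}.

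\subsection{Heat Flow on Functions and on 1-Forms}

If the energy is quadratic, we write $\E(f,g)=\int\la df,dg\ra\,dm$ for the Dirichlet form, $\Delta$ for its generator and $H_t=e^{t\Delta}$. Brownian motion is normalized to have generator $\Delta$. We put $H_\infty f=\int f\,dm$. The set
\[
\D=\{f\in\Lip(X)\cap \mathrm{Dom}(\Delta):\ \Delta f\in L^\infty\}
\]
is an algebra and is stable under composition with smooth functions. Its norm is $\|f\|_\infty+\Lip(f)+\|\Delta f\|_\infty$. We will use the following known facts.

\begin{proposition}\label{facts}
Assume $\RCD(-k,\infty)$ with $k\ge0$.
\begin{itemize}
\item[\bf(i)] {\rm\cite{AGS2,Li}} $H_t$ has a symmetric, strictly positive, Lipschitz kernel $p_t$. As a bounded operator from finite signed measures to $\D$, it depends smoothly on $t>0$. The spectrum of $-\Delta$ is discrete, with gap $\lambda_1>0$.
\item[\bf(ii)] {\rm\cite{AGS2,Sav}} For Lipschitz $f$ the squared slope of $H_tf$ is everywhere at most $e^{2kt}H_t|df|^2$. Moreover, $W_p(H_t\mu,H_t\mu')\le e^{kt}W_p(\mu,\mu')$ for $p=1,2$.
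\item[\bf(iii)] {\rm\cite{Gi,Br}} The Hodge heat flow $\vec H_t$ on $L^2(T^*X)$ is self-adjoint and satisfies
\[
\vec H_t\,df=dH_tf,\qquad |\vec H_t\omega|\le e^{kt}H_t|\omega|.
\]
\item[\bf(iv)] {\rm\cite{GaMo,JLZ}} Under $\RCD(-k,N)$ with $N<\infty$ one has $m(B_r(x))\ge r^N/C$ and $p_t\le Ct^{-N/2}$ for $r,t\le1$. If in addition $k>0$, then a.e.
\[
|d_x\log p_t|^2\le e^{2kt/3}\,\partial_t\log p_t+\frac{Nk}3\,\frac{e^{4kt/3}}{e^{2kt/3}-1}.
\]
\end{itemize}
\end{proposition}

Concerning (i), the dimension-free Harnack inequality of \cite{Li} and the bounded diameter give $(H_tf(x))^2\le C_tH_t(f^2)(y)$ for all $x,y$. This implies that the kernel is bounded and positive. The rest follows from the $L^\infty$-to-Lipschitz regularization.

\subsection{Curvature of Finite Markov Chains}

A \emph{mean} is a smooth, symmetric, concave, $1$-homogeneous function $M:(0,\infty)^2\to(0,\infty)$ with $M(1,1)=1$. It is nondecreasing in each variable and at most the arithmetic mean. By concavity and homogeneity,
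\begin{equation}\label{tangent}
\partial_1M(a,b)\,a'+\partial_2M(a,b)\,b'\ge M(a',b'),
\end{equation}
with equality for $(a',b')=(a,b)$. The main example is the logarithmic mean $\Lambda(a,b)=(a-b)/(\log a-\log b)\ge\sqrt{ab}$.

Let $J$ be a finite symmetric measure on the square of some space. For bounded functions $\psi,\sigma,\rho$ with $\inf\rho>0$, and with $M$ and its derivatives evaluated at $(\rho(x),\rho(y))$, put
\begin{align*}
\A(\rho,\psi)&=\tfrac12\int(\psi(x)-\psi(y))^2\,M\,dJ,\\
\A'(\rho,\psi)[\sigma]&=\tfrac12\int(\psi(x)-\psi(y))^2\big(\partial_1M\,\sigma(x)+\partial_2M\,\sigma(y)\big)\,dJ .
\end{align*}
The polarization of $\A$ in $\psi$ is denoted by $\A(\rho;\psi,\psi')$. For an operator $L$ we set
\[
\B_L(\rho,\psi)=\tfrac12\A'(\rho,\psi)[L\rho]-\A(\rho;\psi,L\psi).
\]

Now consider an irreducible Markov chain on a finite set with rates $Q(x,y)$, reversible probability measure $\pi$, generator $L$ and semigroup $P_t$. Take $J(x,y)=\pi(x)Q(x,y)$. The chain has \emph{$M$-curvature} at least $\kappa$ if $\B_L\ge\kappa\A$. For the arithmetic mean this is the Bakry--\'Emery condition $\Gamma_2\ge\kappa\Gamma$. For $M=\Lambda$ one speaks of \emph{entropic Ricci curvature}. The chain has \emph{Ollivier curvature} at least $\kappa$ with respect to a given metric if $P_t$ contracts the associated distance $W_1$ by the factor $e^{-\kappa t}$.

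With $M=\Lambda$, the formula
\[
\|\dot\rho\|_\rho=\sup\Big\{\int\psi\,\dot\rho\,d\pi:\ \A(\rho,\psi)\le1\Big\}
\]
defines a Riemannian metric on the simplex of positive probability densities. Its distance function $\W$ is the discrete substitute for $W_2$.

\begin{proposition}[\cite{Ma,EM}]\label{discrete}
$\W$ extends to a metric on the closed simplex which induces the usual topology. The semigroup $P_t$ is the gradient flow of the entropy relative to $\pi$. In particular,
\begin{equation}\label{holder}
\W^2(\rho,P_t\rho)\le t\,\Ent(\rho).
\end{equation}
The following are equivalent: the entropic Ricci curvature is at least $\kappa$; the entropy is $\kappa$-convex along $\W$-geodesics; all curves $P_t\rho$ satisfy \eqref{evi} with $\W,\kappa$ in place of $W_2,K$.
\end{proposition}

\subsection{Finite Models}

A \emph{chain on $X$} is a chain as above whose states are the cells of a finite Borel partition of $X$ and for which $\pi(A)=m(A)>0$ for each cell $A$. Functions on the state space are regarded as piecewise constant functions on $X$. The conditional expectation onto these functions is denoted by $E$.

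\begin{definition}
A sequence of chains on $X$ \emph{approximates} $(X,d,m)$ if the maximal diameter of the cells tends to $0$ and if for each $R<\infty$
\[
\sup_{\rho_0,\rho_1\le R}\big|\W_n(\rho_0,\rho_1)-W_2(\rho_0\,m,\rho_1m)\big|\to0 .
\]
The supremum is over probability densities of the $n$-th chain. The approximation is \emph{uniform} if the same holds with $R=\infty$.
\end{definition}

For a uniform approximation, the simplices with the metrics $\W_n$ converge to $(\Prob(X),W_2)$ in the Gromov--Hausdorff sense. These are our main results.

\begin{theorem}\label{main0}
For any space $(X,d,m)$ as above, the following are equivalent.
\begin{itemize}
\item[\bf(i)] It satisfies $\RCD(0,\infty)$.
\item[\bf(ii)] It is approximated by finite chains with nonnegative entropic Ricci curvature.
\item[\bf(iii)] It is approximated by finite chains which have nonnegative $M$-curvature for every mean $M$, and nonnegative Ollivier curvature with respect to metrics $d_n$ that converge uniformly to $d$.
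\end{itemize}
The chains in {\rm(iii)} can be chosen such that $\|P^n_tE_n-H_t\|_{L^2\to L^2}\to0$ for each $t>0$. If the space is $\RCD(0,N)$ for some $N<\infty$, the approximation can also be chosen uniform.
\end{theorem}

\begin{theorem}\label{mainK}
Every compact $\RCD(K,N)$ space with $K<0$ and $N<\infty$ is uniformly approximated by finite chains whose $M$-curvature is at least $61NK$ for every mean $M$. Their Bakry--\'Emery and Ollivier curvatures are at least $K-o(1)$, and their semigroups converge as in Theorem \ref{main0}.

Conversely, a space which is approximated by chains with entropic Ricci curvature at least $\kappa\in\R$ satisfies $\RCD(\kappa,\infty)$.
\end{theorem}

Note that (ii) contains no assumption on the Cheeger energy, and that the bounds in Theorem \ref{main0} hold for each chain without any error term. The norm convergence of the semigroups implies the convergence of all eigenvalues.

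A basic question about synthetic Ricci bounds is whether every space which satisfies them is a limit of classical objects with such bounds. For Riemannian manifolds as the classical objects this is, to our knowledge, open in general, and we do not decide it. The theorems above answer the question for finite Markov chains. In particular, the class of compact $\RCD(0,\infty)$ spaces is exactly the class of limits of the finite theory of Erbar and Maas. For $K\ne0$ we do not obtain the sharp entropic bound $K-o(1)$.

As far as we know, the assertions on entropic curvature are new already for closed Riemannian manifolds. The closest earlier result is due to Gigli and Maas \cite{GM}. They proved the Gromov--Hausdorff convergence for the lattice approximations of the flat torus, which are nonnegatively curved by \cite{EM}, and they observed that convexity of the entropy passes to the limit. Mielke \cite{Mi} treated discretizations in one dimension, and Erbar \cite{Er} translation invariant jump processes on $\R^n$. Convergence of transport metrics in Euclidean settings, without curvature bounds, is studied in \cite{GKM,GT,SW}.

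Curvature notions which tolerate an error at a fixed scale are easier to discretize, see \cite{BS,Ol}, and our argument for Ollivier curvature is of this elementary kind. That the Bakry--\'Emery condition survives subordination goes back to Junge and Mei \cite{JM}.

Nonnegative entropic curvature is usually verified with the help of commuting moves \cite{EM}, as on the Ricci flat graphs of Chung and Yau \cite{CY}. See \cite{Pe} for a formulation by couplings. A curved space without symmetries offers no such moves. In the next chapter we show that the heat flow nevertheless provides a substitute for them.

\section{Stationary Pairs of Brownian Motions on $X$}

For $\tau\in(0,\infty]$ let $J_\tau$ be the symmetric probability measure on $X^2$ with
\[
\int u(x)v(y)\,dJ_\tau=\int u\,H_\tau v\,dm.
\]
Under a curvature bound, $dJ_\tau=p_\tau\,dm\otimes dm$. We write $\A_\tau$ for the form $\A$ built from $J_\tau$.

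\subsection{Integration by Parts on $X^2$}

In this subsection we assume $\RCD(-k,\infty)$ and fix $\tau<\infty$. By choosing a measurable orthonormal frame we regard $L^2(T^*X)$ as a submodule of $L^2(X,m;\ell^2)$. We extend $\vec H_\tau$ by zero on the orthogonal complement.

For unit vectors $a,b\in\ell^2$, the operator $g\mapsto\la a,\vec H_\tau(gb)\ra$ is dominated by $e^{k\tau}H_\tau$. Hence it has a kernel with respect to $J_\tau$ which is bounded by $e^{k\tau}$. Letting $a,b$ run through a countable dense set, we obtain a measurable family of operators $C(x,y)$ on $\ell^2$ with $C(y,x)=C(x,y)^*$ and
\begin{equation}\label{C}
\|C\|\le e^{k\tau},\qquad \int\la\omega(x),C(x,y)\omega'(y)\ra\,dJ_\tau=\int\la\omega,\vec H_\tau\omega'\ra\,dm.
\end{equation}

A \emph{coordinate} is a function on $X^2$ of the form $w(x,y)=f(x)$ or $w(x,y)=f(y)$ with $f\in\D$. We then write $\Delta w$ for $\Delta f(x)$ or $\Delta f(y)$, respectively. Let $\F$ be the algebra of all $F=\Phi(w_1,\dots,w_n)$ with smooth $\Phi$ and coordinates $w_i$. The differential $DF=(d_xF,d_yF)$ is given by the chain rule. For $\alpha\in[0,1]$ put
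\[
\la DF,DG\ra_\alpha=\la d_xF,d_xG\ra+\la d_yF,d_yG\ra+\alpha\la d_xF,C\,d_yG\ra+\alpha\la d_xG,C\,d_yF\ra
\]
and $|DF|_\alpha^2=\la DF,DF\ra_\alpha$. By \eqref{C},
\begin{equation}\label{positive}
|DF|_\alpha^2\ge(1-\alpha e^{k\tau})\,|DF|_0^2 .
\end{equation}

\begin{lemma}\label{ibp}
Let $\Xi=(d_x\log p_\tau,d_y\log p_\tau)$. For every $F\in\F$, every coordinate $w$ and every $\alpha\in[0,1]$,
\[
\int F\,\Delta w\,dJ_\tau=-\int\Big(\la DF,Dw\ra_\alpha+(1-\alpha)\,F\,\la\Xi,Dw\ra_0\Big)\,dJ_\tau .
\]
\end{lemma}

\begin{proof}
By symmetry we may take $w=f(x)$. The right-hand side is affine in $\alpha$. For $\alpha=0$ the claim is the usual integration by parts in $x$ for fixed $y$.

Let $\alpha=1$ and first let $F=u(x)v(y)$ with $u,v\in\D$. By \eqref{C} and $\vec H_\tau dv=dH_\tau v$,
\begin{align*}
\int\la DF,Dw\ra_1\,dJ_\tau&=\int\la df,du\ra\,H_\tau v\,dm+\int u\,\la df,dH_\tau v\ra\,dm\\
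&=\E(f,u\,H_\tau v)=-\int F\,\Delta w\,dJ_\tau .
\end{align*}
This settles the case of polynomials $\Phi$. These are dense in $C^1$ on each compact cube.
\end{proof}

The point of the lemma is that for $\alpha=1$ no drift term appears.

\subsection{The Coupled Process}

\begin{theorem}\label{coupling}
Assume that the Cheeger energy is quadratic and that each bounded $f$ with $|df|\le1$ a.e.\ has a $1$-Lipschitz representative. Then the following are equivalent.
\begin{itemize}
\item[\bf(i)] $(X,d,m)$ satisfies $\RCD(0,\infty)$.
\item[\bf(ii)] For each $\tau>0$ there is a continuous, stationary, reversible Markov process $Z_s=(B^1_s,B^2_s)$ on $X^2$ with invariant law $J_\tau$ such that
\[
\EE\big[f(B^i_s)\,\big|\,Z_0\big]=H_sf(B^i_0)\qquad(i=1,2,\ s\ge0,\ f\in L^2).
\]
\item[\bf(iii)] For every mean, all $s,\tau>0$ and all bounded $\psi,\rho$ with $\inf\rho>0$,
\begin{equation}\label{comm0}
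\A_\tau(\rho,H_s\psi)\le\A_\tau(H_s\rho,\psi).
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
``(i)$\Longrightarrow$(ii)'': Put $\hat\E(F,G)=\int\la DF,DG\ra_1\,dJ_\tau$ on $\F$, which is dense in $L^2(J_\tau)$. This form is nonnegative by \eqref{positive} with $k=0$. For $G=\Phi(w_1,\dots,w_n)$, Lemma \ref{ibp} applied to the functions $F\,\partial_i\Phi$ gives
\[
\hat\E(F,G)=-\int F\Big(\sum_i\partial_i\Phi\,\Delta w_i+\sum_{i,j}\partial_i\partial_j\Phi\,\la Dw_i,Dw_j\ra_1\Big)\,dJ_\tau .
\]
The bracket is a bounded function, so $\hat\E$ is closable. If $\chi$ is smooth with $|\chi'|\le1$, then $\chi(F)\in\F$ and $\hat\E(\chi(F),\chi(F))\le\hat\E(F,F)$. Hence the closure is a Dirichlet form \cite[Thm.~3.1.1]{FOT}. Its semigroup $T_s$ is symmetric and Markovian, and $T_s1=1$.

Let $w$ be a coordinate coming from an eigenfunction of $-\Delta$ with eigenvalue $\lambda$. Then $\hat\E(F,w)=\lambda\int Fw\,dJ_\tau$ for all $F\in\F$, and thus $T_sw=e^{-\lambda s}w$. Both marginals of $J_\tau$ equal $m$. Therefore $T_s$ acts as $H_s$ on all $L^2$-functions of $x$ alone, and on all $L^2$-functions of $y$ alone.

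Let $Z$ be the stationary process with semigroup $T_s$. Each of its components has the finite-dimensional distributions of a Brownian motion. So each component, and hence $Z$, has a continuous modification.

``(ii)$\Longrightarrow$(iii)'': Write $Z_0=(x,y)$ and $Z_s=(x',y')$. We apply Jensen's inequality twice, conditioning first on $Z_0$ and then on $Z_s$:
\begin{align*}
2\A_\tau(\rho,H_s\psi)&\le\EE\big[(\psi(x')-\psi(y'))^2\,M(\rho(x),\rho(y))\big]\\
&\le\EE\big[(\psi(x')-\psi(y'))^2\,M(H_s\rho(x'),H_s\rho(y'))\big]=2\A_\tau(H_s\rho,\psi).
\end{align*}
The second step uses the concavity of $M$ and the reversibility of $Z$.

``(iii)$\Longrightarrow$(i)'': For the arithmetic mean and bounded $\rho,f\in\mathrm{Dom}(\E)$,
\[
\tau^{-1}\A_\tau(\rho,f)\to\E(f,\rho f)-\tfrac12\E(f^2,\rho)=\int\rho\,|df|^2dm\qquad(\tau\to0).
\]
Since $\A_\tau$ is now linear in $\rho$, inequality \eqref{comm0} extends to $\rho\ge0$. In the limit it gives $|dH_s\psi|^2\le H_s|d\psi|^2$. This gradient estimate implies (i) by \cite{AGS3}.
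\end{proof}

Two independent stationary Brownian motions show in the same way that \eqref{comm0} holds for $\tau=\infty$, whatever the curvature bound.

\begin{remark}
Sturm \cite{St} constructed couplings on $\RCD(0,\infty)$ spaces for which $d(B^1_s,B^2_s)$ is pathwise nonincreasing. Here we give up this monotonicity and obtain reversibility in exchange. As a result, any three consecutive corners of the quadrangle $(x,y,y',x')$ form a Markov chain for the heat kernel. In this sense heat steps of lengths $\tau$ and $s$ commute.

On a manifold, $C(x,y)$ is the expectation of the damped parallel transport along the Brownian bridge between $x$ and $y$. The form $\hat\E$ is thus closely related to the damped gradient on path space of Fang and Malliavin \cite{FM}.
\end{remark}

\subsection{Negative Curvature Bounds}

For $k>0$ the form $\hat\E$ need not be nonnegative. We then use Lemma \ref{ibp} with $\alpha<1$ and pay for the drift with the Li--Yau inequality. Let $\B_{\Delta,\tau}$ denote $\B_\Delta$ built from $J_\tau$.

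\begin{proposition}\label{negative}
Assume $\RCD(-k,N)$ with $k>0$ and $N<\infty$. For every mean, all $\psi,\rho\in\D$ with $\rho>0$, and all $\tau\le1/k$,
\[
\B_{\Delta,\tau}(\rho,\psi)\ge-14k\,\tau\,\partial_\tau\A_\tau(\rho,\psi)-32kN\,\A_\tau(\rho,\psi).
\]
Moreover, $\B_{\Delta,\infty}(\rho,\psi)\ge0$.
\end{proposition}

\begin{proof}
Put $U=\psi(x)-\psi(y)$, $\rho_1=\rho(x)$, $\rho_2=\rho(y)$ and $\alpha=e^{-2k\tau}$. Write $M_i,M_{ij}$ for the derivatives of $M$ at $(\rho_1,\rho_2)$. All integrals are with respect to $J_\tau$. By definition,
\[
2\B_{\Delta,\tau}=\tfrac12\sum_i\int U^2M_i\,\Delta\rho_i-\int MU\,\Delta U .
\]
We apply Lemma \ref{ibp} to both terms. The two contributions $\int U\la DU,DM\ra_\alpha$ cancel, and there remains
\begin{align*}
2\B_{\Delta,\tau}={}&\int M|DU|_\alpha^2-\tfrac12\int U^2\sum_{i,j}M_{ij}\la D\rho_i,D\rho_j\ra_\alpha\\
&+(1-\alpha)\int\Big(MU\la\Xi,DU\ra_0-\tfrac12U^2\la\Xi,DM\ra_0\Big).
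\end{align*}
By \eqref{positive} we have $|DF|^2_\alpha\ge(1-e^{-k\tau})|DF|_0^2\ge\frac{1-\alpha}2|DF|_0^2$. Since $M$ is concave, the second term on the right, including its sign, is therefore nonnegative. The heat equation for $p_\tau$ in both variables gives
\[
\int\la\Xi,D(MU^2)\ra_0=-2\int MU^2\,\partial_\tau\log p_\tau .
\]
We use this identity to eliminate $DM$ and obtain
\begin{align*}
2\B_{\Delta,\tau}&\ge(1-\alpha)\int M\Big(\tfrac12|DU|_0^2+2U\la\Xi,DU\ra_0+U^2\,\partial_\tau\log p_\tau\Big)\\
&\ge(1-\alpha)\int MU^2\big(\partial_\tau\log p_\tau-2|\Xi|_0^2\big).
\end{align*}
Let $z=\partial_\tau\log p_\tau+2N/\tau$. For $k\tau\le1$, Proposition \ref{facts}(iv) implies $|d_x\log p_\tau|^2\le e^{2k\tau/3}z$. Hence $z\ge0$ and $|\Xi|_0^2\le4z$. It follows that
\[
\partial_\tau\log p_\tau-2|\Xi|_0^2\ge-(7z+2N/\tau).
\]
Since $1-\alpha\le2k\tau$, we arrive at
\[
2\B_{\Delta,\tau}\ge-2k\int MU^2\big(7\tau\,\partial_\tau\log p_\tau+16N\big),
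\]
which is the first claim. For $\tau=\infty$ the same computation applies with $C=0$ and $\Xi=0$, and only the two nonnegative terms are left.
\end{proof}

\section{Finite Models}

In the first two subsections we assume either $\RCD(0,\infty)$, in which case $k=0$, or $\RCD(-k,N)$ with $k>0$ and $N<\infty$.

\subsection{Construction and Curvature Bounds}

Let $T=1/(1+k)$. For small $\tau>0$ put
\[
\nu(ds)=\tau s^{-3}\,1_{[\tau,T]}(s)\,ds,\qquad\eps=\sqrt\tau,\qquad q=\nu([\tau,T])+\eps .
\]
As $\tau\to0$,
\begin{equation}\label{moments}
\int s\,d\nu=1-\tau/T\to1,\qquad\int s^2\,d\nu\to0,\qquad 2\tau q\to1 .
\end{equation}
We consider the jump kernel and the generator
\[
j=\int p_s\,\nu(ds)+\eps,\qquad L=\int(H_s-I)\,\nu(ds)+\eps\,(H_\infty-I).
\]
The kernel $j$ is continuous and symmetric, and $\int j(x,y)\,dm(y)=q$. From now on, $\A$ and $\B$ are built from $J=j\,m\otimes m$. Thus $\A=\int\A_s\,\nu(ds)+\eps\A_\infty$.

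\begin{lemma}\label{commute}
Put $\gamma=0$ if $k=0$ and $\gamma=60Nk$ if $k>0$. If $\tau$ is small, then for every mean, every $s>0$ and all bounded $\psi,\rho$ with $\inf\rho>0$,
\begin{equation}\label{comm}
\A(\rho,H_s\psi)\le e^{2\gamma s}\A(H_s\rho,\psi).
\end{equation}
For the arithmetic mean one can take $\gamma=k$.
\end{lemma}

\begin{proof}
For $k=0$, integrate \eqref{comm0}. Let $k>0$ and first let $\rho,\psi\in\D$. Integration by parts in $s$ gives
\[
\int s\,\partial_s\A_s\,\nu(ds)\le\tau T^{-2}\A_T+2\int\A_s\,\nu(ds).
\]
Also $\A_T\le\|p_T\|_\infty\A_\infty$. Thus Proposition \ref{negative} yields
\[
\B_\Delta\ge-(28+32N)k\int\A_s\,\nu(ds)-14k\tau T^{-2}\|p_T\|_\infty\A_\infty\ge-\gamma\A
\]
as soon as $\tau$ is small, since $\tau/\eps\to0$.

For bounded $\rho$ and $\psi$, the function $u\mapsto\A(H_u\rho,H_{s-u}\psi)$ is continuous on $[0,s]$. On $(0,s)$ it has the derivative $2\B_\Delta(H_u\rho,H_{s-u}\psi)$. Gronwall's lemma gives \eqref{comm}.

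For the arithmetic mean we have $2\A_r(\rho,f)=\int\rho\,\big(V_rf+(H_rf-f)^2\big)\,dm$, where
\begin{equation}\label{variance}
V_rf=H_r(f^2)-(H_rf)^2=2\int_0^rH_u|dH_{r-u}f|^2\,du .
\end{equation}
The gradient estimate gives $V_rH_s\psi\le e^{2ks}H_sV_r\psi$. Jensen's inequality gives $(H_rH_s\psi-H_s\psi)^2\le H_s\big((H_r\psi-\psi)^2\big)$. Together with \eqref{comm0} for $\A_\infty$ this proves the last assertion.
\end{proof}

Next we discretize. Take a maximal $h/2$-separated subset of $X$ and a corresponding Borel partition into Voronoi cells. Each cell $A$ has diameter at most $h$ and contains the open ball of radius $h/4$ around its center $c_A$. Let $\bar j$ be the average of $j$ over products of cells, and let $\eta=\|j-\bar j\|_\infty$. We choose $h$ so small that
\begin{equation}\label{mesh}
\eta^2\le\frac{\eps^3}{4q},\qquad h\le\frac{\eps^2}q .
\end{equation}
In particular $\eta\le\eps/2$. If $N<\infty$, then $\Lip(j)\le C\tau^{-(N+3)/2}$ by the kernel bound and the $L^\infty$-to-Lipschitz regularization. In this case we take $h=\tau^{N+4}$, which satisfies \eqref{mesh} for small $\tau$.

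\emph{Our finite model is the chain on the cells with rates $Q(A,B)=\bar j(A,B)\,m(B)$.} It is irreducible, and it is reversible with respect to $\pi(A)=m(A)$. Its generator is the restriction to piecewise constant functions of
\[
\bar Lf(x)=\int\bar j(x,y)f(y)\,dm(y)-q\,f(x).
\]
On piecewise constant functions, the forms $\A$ and $\A'$ of the chain coincide with those built from $j$. Moreover,
\begin{equation}\label{LL}
\|\bar Lf-Lf\|_\infty\le\eta\,\|f\|_{L^1},\qquad\bar L1=L1=0 .
\end{equation}

\begin{proposition}\label{curvature}
Let $M$ be a mean for which \eqref{comm} holds with the constant $\gamma$. Then the $M$-curvature of the finite model is at least $-\frac12\int(e^{2\gamma s}-1)\,\nu(ds)$.
\end{proposition}

\begin{proof}
Let $\rho>0$ and $\psi$ be piecewise constant. We may assume $\int\rho\,dm=1$. We abbreviate $\A=\A(\rho,\psi)$ and $\A'[\sigma]=\A'(\rho,\psi)[\sigma]$. By \eqref{tangent}, $\A'[\rho]=\A$ and $\A'[\sigma]\ge\A(\sigma,\psi)$. Hence
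\[
\B_{H_s-I}(\rho,\psi)=\tfrac12\A'[H_s\rho]+\tfrac12\A-\A(\rho;\psi,H_s\psi).
\]
For $s<\infty$, Young's inequality and \eqref{comm} give
\[
\A(\rho;\psi,H_s\psi)\le\tfrac12e^{2\gamma s}\A+\tfrac12\A(H_s\rho,\psi),
\]
so that $\B_{H_s-I}\ge-\frac12(e^{2\gamma s}-1)\A$. For $s=\infty$ we get $\B_{H_\infty-I}=\frac12\A'[1]+\frac12\A$.

This last term absorbs the discretization error. Put $g=\bar L\psi-L\psi$. By \eqref{LL} we have $\bar L\rho\ge L\rho-\eta$ and $g^2\le\eta^2\,\Var(\psi)$. Since $M$ is at most the arithmetic mean, $\A(\rho,g)\le2q\eta^2\,\Var(\psi)$. Since $j\ge\eps$, we have $\A'[1]\ge\A(1,\psi)\ge\eps\,\Var(\psi)$. Finally, $\A'[\sigma]$ is monotone in $\sigma$. Therefore
\begin{align*}
\B_{\bar L}-\int\B_{H_s-I}\,\nu(ds)&\ge\frac{\eps-\eta}2\,\A'[1]+\frac\eps2\,\A-\A(\rho;\psi,g)\\
&\ge\frac\eps4\,\A'[1]-\frac1{2\eps}\,\A(\rho,g)\\
&\ge\Big(\frac{\eps^2}4-\frac{q\eta^2}\eps\Big)\Var(\psi)\ \ge\ 0
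\end{align*}
by \eqref{mesh}.
\end{proof}

\begin{proposition}\label{ollivier}
Let $\beta=4eqh/\eps$ and $\bar d(A,B)=d(c_A,c_B)+\beta$ for $A\ne B$. The Ollivier curvature of the finite model with respect to $\bar d$ is at least $-\int(e^{ks}-1)\,\nu(ds)$.
\end{proposition}

\begin{proof}
Write $\bar L=q(P-I)$, and let $m_A$ be the normalized restriction of $m$ to $A$. Then $qP(A,\cdot)$ is the image of $\int H_sm_A\,\nu(ds)+\eps\,m$ in the set of cells. We use Proposition \ref{facts}(ii) and $ks\le1$. For $A\ne B$ and for $W_1$ taken with respect to $\bar d$, this gives
\begin{align*}
q\,W_1\big(P(A,\cdot),P(B,\cdot)\big)&\le\int\Big(e^{ks}\big(d(c_A,c_B)+2h\big)+2h+\beta\Big)\,\nu(ds)\\
&\le\bar d(A,B)\int e^{ks}\,\nu(ds)+\eps\beta\\
&\le\bar d(A,B)\Big(q+\int(e^{ks}-1)\,\nu(ds)\Big).
\end{align*}
Now expand $P_t=e^{-qt}e^{qtP}$ in a power series.
\end{proof}

By \eqref{mesh} we have $\beta\le4e\eps$, so $\bar d$ converges uniformly to $d$.

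\subsection{Convergence}

In this subsection $\A$ refers to the logarithmic mean. For fixed $t>0$, the constants $c_t,C_t>0$ do not depend on $\tau$. The symbol $o(1)$ denotes a quantity which tends to $0$ as $\tau\to0$ for fixed $t$, uniformly in the functions and measures under consideration.

\begin{lemma}\label{semigroup}
We have $\|P_tE-H_t\|_{L^2\to L^2}=o(1)$. Moreover, for small $\tau$,
\begin{equation}\label{gap}
\A(\rho,\psi)\ge\tfrac12\lambda_1\cdot\inf\rho\cdot\Var(\psi).
\end{equation}
\end{lemma}

\begin{proof}
On functions of mean zero, $L=-\varphi(-\Delta)$ with
\[
\varphi(\lambda)=\eps+\int(1-e^{-\lambda s})\,\nu(ds).
\]
This function is increasing, and by \eqref{moments} it converges to $\lambda$ locally uniformly. This gives \eqref{gap} and $\|e^{tL}-H_t\|=o(1)$. By \eqref{LL} and Duhamel's formula, $\|e^{t\bar L}-e^{tL}\|\le t\eta$. Finally, $e^{t\bar L}=P_tE+e^{-qt}(I-E)$.
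\end{proof}

\begin{lemma}\label{lower}
$\limsup_{\tau\to0}\,\sup\,\big(W_2(\rho_0,\rho_1)-\W(\rho_0,\rho_1)\big)\le0$, where the supremum is over all piecewise constant probability densities.
\end{lemma}

\begin{proof}
Fix $t>0$. Let $\phi$ be Lipschitz with $\Lip(\phi)\le2\,\diam X$, and put $f=H_t\phi$. By \eqref{variance} and Proposition \ref{facts}(i),(ii), for $s\le T$,
\[
\tfrac12\big(V_sf+(H_sf-f)^2\big)\le s\,e^{2k(s+t)}H_{s+t}|d\phi|^2+C_ts^2\le s\,e^{2kt}H_t|d\phi|^2+C_ts^2 .
\]
We integrate against $\nu$ and bound $\Lambda$ by the arithmetic mean. Replacing $f$ by $Ef$ changes $\A^{1/2}$ by at most $C_th\sqrt q=o(1)$. Hence, for every positive probability density $\rho$,
\begin{equation}\label{upperA}
\A(\rho,EH_t\phi)\le e^{2kt}\int\rho\,H_t|d\phi|^2\,dm+o(1).
\end{equation}

Now let $\Lip(\phi_0)\le\diam X$ and
\[
\phi_u(x)=\inf_y\Big[\phi_0(y)+\frac{d^2(x,y)}{2u}\Big].
\]
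Then $\Lip(\phi_u)\le2\,\diam X$, and $\partial_u\phi_u+\frac12|d\phi_u|^2\le0$ a.e.\ \cite{AGS1}. Along a smooth curve $(\rho_u)_{u\in[0,1]}$ of positive densities of the chain, for a.e.\ $u$,
\begin{align*}
\frac d{du}\int\rho_u\,H_t\phi_u\,dm&\le-\frac12\int\rho_u\,H_t|d\phi_u|^2dm\\
&\qquad+\frac{e^{-2kt}}2\A(\rho_u,EH_t\phi_u)+\frac{e^{2kt}}2\|\dot\rho_u\|^2_{\rho_u}\\
&\le\frac{e^{2kt}}2\|\dot\rho_u\|_{\rho_u}^2+o(1)
\end{align*}
by \eqref{upperA}. Kantorovich duality now gives
\[
W_2(H_t\rho_0,H_t\rho_1)\le e^{kt}\,\W(\rho_0,\rho_1)+o(1).
\]
By continuity this includes densities with zeros.

The maps $H_t$, $t\le1$, are equicontinuous on the compact space $\Prob(X)$. Hence $\sup_\mu W_2(\mu,H_t\mu)\to0$ as $t\to0$. Only pairs with $\W\le\diam X$ matter, so the claim follows.
\end{proof}

\begin{lemma}\label{upper}
For each $R<\infty$ we have $\limsup_{\tau\to0}\,\sup\,\big(\W(\rho_0,\rho_1)-W_2(\rho_0,\rho_1)\big)\le0$, where the supremum is over all piecewise constant probability densities bounded by $R$.
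\end{lemma}

\begin{proof}
Fix $t>0$. Let $\mu\in\Prob(X)$, and let $\psi$ be bounded with mean zero. Put $g=H_t\mu$, $v=\sqrt g$ and $f=H_t\psi$. Then $g\ge c_t$. The norms of $v$ and $f$ in $\D$ are at most $C_t$ and $C_t\Var(\psi)^{1/2}$, respectively.

For $a,b\in\D$ the spectral theorem gives, with the scalar product of $L^2(m)$,
\[
|\la a,(H_s-I)b\ra+s\,\E(a,b)|\le\tfrac12s^2\|\Delta a\|_2\|\Delta b\|_2 .
\]
Since $\Lambda$ dominates the geometric mean,
\begin{align*}
\A_s(g,f)&\ge\tfrac12\int v(x)v(y)\,(f(x)-f(y))^2\,dJ_s\\
&=\la vf^2,(H_s-I)v\ra-\la vf,(H_s-I)(vf)\ra\\
&\ge s\big(\E(vf,vf)-\E(vf^2,v)\big)-C_ts^2\,\Var(\psi)\\
&=s\int g\,|df|^2dm-C_ts^2\,\Var(\psi).
\end{align*}
We integrate against $\nu$ and use \eqref{moments} and \eqref{comm}. This gives
\[
\int g\,|df|^2dm\le e^{2\gamma t}\A(H_{2t}\mu,\psi)+o(1)\,\Var(\psi).
\]
The density $H_{2t}\mu$ is $C_t$-Lipschitz and at least $c_t$. Thus $EH_{2t}\mu\ge(1-o(1))H_{2t}\mu$, and with \eqref{gap} we conclude that
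\begin{equation}\label{lowerA}
\int H_t\mu\cdot|dH_t\psi|^2\,dm\le\big(e^{2\gamma t}+o(1)\big)\,\A(EH_{2t}\mu,\psi).
\end{equation}

Let $(\mu_u)$ be a $W_2$-geodesic from $\rho_0\,m$ to $\rho_1m$. Then $r_u=EH_{2t}\mu_u$ is a Lipschitz curve of positive densities of the chain. By Proposition \ref{facts}(ii), for a.e.\ $u$ and all piecewise constant $\psi$,
\[
\Big|\int\psi\,\dot r_u\,dm\Big|=\Big|\frac d{du}\int H_{2t}\psi\,d\mu_u\Big|\le e^{kt}\,W_2(\rho_0,\rho_1)\Big(\int H_t\mu_u\cdot|dH_t\psi|^2dm\Big)^{1/2}.
\]
Together with \eqref{lowerA} this shows
\[
\W(r_0,r_1)\le e^{(k+\gamma)t}\,W_2(\rho_0,\rho_1)+o(1).
\]

It remains to join $\rho_i$ to $r_i$. By \eqref{holder}, $\W(\rho_i,P_{2t}\rho_i)\le\sqrt{2t\log R}$. The segment $(1-u)P_{2t}\rho_i+u\,r_i$ is bounded below by $u\,c_t$. By \eqref{gap} its speed is at most $C_t\,u^{-1/2}\|P_{2t}\rho_i-r_i\|_2$. So its length is $o(1)$ by Lemma \ref{semigroup}. Altogether,
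\[
\W(\rho_0,\rho_1)\le2\sqrt{2t\log R}+e^{(k+\gamma)t}\,W_2(\rho_0,\rho_1)+o(1).
\]
Let first $\tau\to0$ and then $t\to0$.
\end{proof}

\begin{lemma}\label{uniform}
If the space is $\RCD(-k,N)$ with $N<\infty$, then Lemma \ref{upper} also holds for $R=\infty$.
\end{lemma}

\begin{proof}
Put $a=N(N+4)$. By the choice of $h$, every probability density $\rho$ of the chain satisfies $\rho\le C\tau^{-a}$.

We have $e^{tL}=\EE[H_{S_t}]$, where $S_t\in[0,\infty]$ is a compound Poisson process. Its jumps have size at least $\tau$ and occur at rate $q\ge1/(4\tau)$. The lower tail bound for the Poisson distribution shows that $S_t<t/8$ has probability at most $e^{-t/(32\tau)}$. By \eqref{LL} and Duhamel's formula, $\|P_t\rho-e^{tL}\rho\|_\infty\le t\eta$. Hence, for $t\le1$,
\[
\|P_t\rho\|_\infty\le Ct^{-N/2}+C\tau^{-a}e^{-t/(32\tau)}+t\eta\le C\,t^{-a}
\]
with $C$ independent of $\tau$ and $\rho$. Applying \eqref{holder} on the intervals $[2^{-i-1}t,2^{-i}t]$ and summing over $i$, we obtain
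\[
\W(\rho,P_t\rho)\le\omega(t):=C\sqrt{t\log(2/t)} .
\]
By Lemma \ref{lower}, also $W_2(\rho,P_t\rho)\le\omega(t)+o(1)$. Lemma \ref{upper} applies to $P_t\rho_0$ and $P_t\rho_1$. Therefore
\[
\W(\rho_0,\rho_1)\le W_2(\rho_0,\rho_1)+4\omega(t)+o(1),
\]
and $\omega(t)\to0$ as $t\to0$.
\end{proof}

\subsection{Stability and Conclusion}

The converse direction follows the usual stability argument for \eqref{evi}, cf.\ \cite{AGS2,GM}. No curvature assumption on $X$ is made here.

\begin{proposition}\label{stable}
If $(X,d,m)$ is approximated by chains with entropic Ricci curvature at least $\kappa$, then it satisfies $\RCD(\kappa,\infty)$.
\end{proposition}

\begin{proof}
Let $\rho\le R$ be a probability density on $X$, and put $\rho^n_t=P^n_tE_n\rho\le R$. By \eqref{holder} and the definition of approximation,
\[
W_2(\rho_s^n,\rho_t^n)\le\sqrt{|t-s|\log R}+\delta_n\qquad\text{with }\delta_n\to0 .
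\]
Since $\Prob(X)$ is compact, a subsequence converges for every $t\ge0$ to a continuous curve $(\mu_t)$. Since the cells shrink, $\mu_0=\rho\,m$.

Let $\sigma$ be a bounded probability density. By Proposition \ref{discrete}, inequality \eqref{evi} holds for $\W_n$, $\rho^n_t$ and $E_n\sigma$. All distances in it converge to the corresponding Wasserstein distances. Moreover,
\[
\Ent(E_n\sigma)\le\Ent(\sigma),\qquad\Ent(\mu_t)\le\liminf_n\Ent(\rho_t^n).
\]
Thus $(\mu_t)$ satisfies \eqref{evi} with $K=\kappa$ for bounded $\sigma$. By truncation it does so for all $\sigma$ of finite entropy.

Bounded densities are dense in $\Prob(X)$, and solutions of \eqref{evi} depend Lipschitz continuously on their initial data \cite{AGS2}. By lower semicontinuity of the entropy, the limit curves again solve \eqref{evi}. Hence a solution starts from every $\mu_0\in\Prob(X)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main0} and \ref{mainK}]
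Take the finite models along a sequence $\tau\to0$. By Lemmas \ref{lower} and \ref{upper} they approximate $X$. For $N<\infty$ they do so uniformly, by Lemma \ref{uniform}. Their semigroups converge by Lemma \ref{semigroup}.

If $k=0$, then $\gamma=0$, and Propositions \ref{curvature} and \ref{ollivier} give the lower bound $0$ for every chain of the sequence. This proves (i)$\Longrightarrow$(iii) in Theorem \ref{main0}. The implication (iii)$\Longrightarrow$(ii) is trivial.

If $k=-K>0$, then by \eqref{moments} the bounds in these two propositions converge to $-\gamma$ and $-k$, respectively. Here $\gamma=60Nk$ for every mean, and $\gamma=k$ for the arithmetic mean. This gives the first part of Theorem \ref{mainK}.

The remaining implications of both theorems are contained in Proposition \ref{stable}.
\end{proof}

\end{document}
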